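\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\hP}{\widehat P}
\newcommand{\hf}{\widehat f}
\newcommand{\Cord}{C_{\mathrm{ord}}}
\newcommand{\Csep}{C_{\mathrm{sep}}}

\title[The pants graph in complexity three]{Quasi-isometries of the Pants Graph and of the Weil--Petersson Metric in Complexity Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the large-scale geometry of the Weil--Petersson metric for the three surfaces of complexity three: the closed surface of genus two, the torus with three punctures, and the sphere with six punctures. Bowditch proved that this metric is quasi-isometrically rigid for all but finitely many surfaces. These three are among the exceptions: the metric is relatively hyperbolic, and its maximal product regions do not overlap. We prove that it is nevertheless rigid. Every quasi-isometry of Teichm\"uller space, or equivalently of the pants graph, is at bounded distance from an extended mapping class. We also prove that the spaces of the torus with three punctures and of the closed surface of genus two are not quasi-isometric. The main step shows that a quasi-isometry transports two-dimensional cycles of the complex of curves, keeping track of those vertices which correspond to product regions. The cycles having exactly three such vertices then yield an automorphism of the complex of separating curves.
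\end{abstract}

\maketitle

\section{Introduction}

Let $S=S_{g,n}$ be the connected orientable surface of genus $g$ with $n$ punctures. Its {\it complexity} is $\xi(S)=3g-3+n$. We write $\Mod^\pm(S)$ for its extended mapping class group and $\T(S)$ for its Teichm\"uller space. The {\it pants graph} $P(S)$ has a vertex for each pants decomposition of $S$ and an edge for each elementary move. Brock \cite{brock} proved that $P(S)$ is equivariantly quasi-isometric to $\T(S)$ with the Weil--Petersson metric.

A space on which $\Mod^\pm(S)$ acts is {\it quasi-isometrically rigid} if each of its quasi-isometries is at bounded distance from an element of $\Mod^\pm(S)$. Apart from surfaces of complexity at most two, rigidity is known for the mapping class group (\cite{hamenstadt}, \cite{bkmm}), for the complex of curves \cite{rs}, and for the Teichm\"uller metric (\cite{emr}, \cite{bowditchT}). For the Weil--Petersson metric, Bowditch \cite{bowditchWP} proved rigidity, and the corresponding quasi-isometric classification, apart from finitely many cases. Mangioni and Sisto \cite{ms} gave another proof of rigidity for spheres with at least seven punctures.

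These proofs read the disjointness of curves from the overlaps of the maximal product regions of $P(S)$. They do not apply to the surfaces of complexity three, which are $S_{2,0}$, $S_{1,3}$ and $S_{0,6}$. For these surfaces, Brock and Masur \cite{bm} showed that $P(S)$ is hyperbolic relative to a family of products of two Farey graphs. A quasi-isometry permutes these products, but any two of them have bounded coarse intersection, and each has a very large group of quasi-isometries. Our main result settles the rigidity and classification problems for all three surfaces.

\begin{thm}\label{thm:main}
Let $S$ be $S_{2,0}$, $S_{1,3}$ or $S_{0,6}$.
\begin{enumerate}
\item Every quasi-isometry from $P(S)$ to itself is at bounded distance from an element of $\Mod^\pm(S)$. The bound depends only on the quasi-isometry constants.
\item $P(S_{1,3})$ is not quasi-isometric to $P(S_{2,0})$ or to $P(S_{0,6})$.
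\end{enumerate}
The same statements hold for the Teichm\"uller spaces with the Weil--Petersson metric.
\end{thm}

Note that $P(S_{2,0})$ and $P(S_{0,6})$ are quasi-isometric, by means of the hyperelliptic involution.

The product regions correspond to the {\it bisecting} curves, those which cut $S$ into two pieces of complexity one. A quasi-isometry therefore permutes the bisecting curves. No two of these curves are disjoint, so another relation among them is needed. The relation which we use is that of being the set of bisecting vertices of a $2$-cycle of the complex of curves. To see that a quasi-isometry respects it, we realize the cycle in $P(S)$ by a sequence of chains of fixed size, using higher and higher powers of Dehn twists. The images of these chains spiral around certain curves, and these curves form a new cycle.

Rafi and Schleimer \cite{rs} showed that paths which avoid a large ball allow a quasi-isometry of the complex of curves to detect large subsurface projections. We use their idea, together with a version of it one dimension higher. The discs which this requires come from general position in the space of measured laminations, in the spirit of Gabai's work on ending laminations \cite{gabai}. The proof ends with the theorems of Korkmaz \cite{korkmaz}, Luo \cite{luo} and Kida \cite{kida} on simplicial automorphisms, which extend Ivanov's theorem \cite{ivanov}.

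The paper is organized as follows.

Section 2 collects facts about pants graphs, subsurface projections and geodesic laminations.

In Section 3, we construct paths and discs in $P(S)$ which stay far from all pants decompositions containing a given multicurve.

In Section 4, we describe the product regions and recall how quasi-isometries act on them.

In Section 5, we introduce the ultrapower of $P(S)$, a convenient setting for sequences of twisted pants decompositions.

In Section 6, we prove that a quasi-isometry transports $2$-cycles of the complex of curves.

In Section 7, we study the cycles with exactly three bisecting vertices.

In Section 8, we use these cycles to make a quasi-isometry act on the curves which surround two punctures.

Section 9 contains the proof of Theorem \ref{thm:main} and the computation of the quasi-isometry groups.

\section{Preliminaries on surfaces}

A {\it curve} is an isotopy class of essential, nonperipheral simple closed curves. Two curves are {\it disjoint} if their intersection number is zero, and otherwise they {\it cross}. A {\it multicurve} is a set of pairwise disjoint curves. The multicurves are the simplices of the complex of curves $C(S)$. The separating curves span a subcomplex $\Csep(S)$. All chains and homology groups have coefficients in $\mathbb Z/2$.

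\begin{thm}[\cite{korkmaz}, \cite{luo}, {\cite[Theorem 1.2]{kida}}]\label{thm:aut}
If $S$ is $S_{0,6}$ or $S_{1,3}$, then the natural map $\Mod^\pm(S)\to\mathrm{Aut}(\Csep(S))$ is an isomorphism.
\end{thm}

Graphs carry their path metrics $d$. A map $f$ is a {\it $K$-quasi-isometry} if its image is $K$-dense and
\[
d(x,x')/K-K\le d(fx,fx')\le K\,d(x,x')+K .
\]

We write $P=P(S)$. For a multicurve $\tau$, the pants decompositions containing $\tau$ span a subgraph $P_\tau$. Adjacent vertices of $P$ have intersection number at most two. Conversely, a bound on $i(x,x')$ gives a bound on $d(x,x')$, since it leaves only finitely many orbits of pairs.

A {\it subsurface} is always connected, essential, and of complexity at least one; $S$ itself is allowed. We treat its boundary components as punctures. A curve {\it cuts} a subsurface $Y$ if it cannot be isotoped off $Y$. If two multicurves $\sigma,\tau$ cut $Y$, then $d_Y(\sigma,\tau)$ is the diameter of the union of their projections to the curve graph of $Y$. When $\xi(Y)=1$, this graph is the Farey graph $F(Y)$. Every pants decomposition cuts every subsurface.

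We use the following standard facts, in which $A$ depends only on $S$.
\begin{itemize}
\item[(P1)] $d_Y(x,x')\le A\,d(x,x')+A$ for all $Y$ and all $x,x'\in P$.
\item[(P2)] If $d_Y(x,x')\le r$ for all $Y$, then $d(x,x')$ is bounded in terms of $r$.
\item[(P3)] Given $x\in P$ and a multicurve $\tau$, there is $x'\in P_\tau$ with $d_Y(x,x')\le A$ for every $Y$ not cut by $\tau$.
\end{itemize}
The first two are due to Masur and Minsky \cite{mm2}; (P2) is part of their distance formula. For (P3), extend $x$ to a marking and project it to the complement of $\tau$, as in \cite[Section 2]{bmin}.

\begin{defn}
For a nonempty multicurve $\tau$ and $x\in P$, let
\[
\delta_\tau(x)=\sup\{\,d_Y(x,c)\;:\;c\in\tau,\ Y\text{ is cut by }c\,\}.
\]
\end{defn}

Note that $\delta_\sigma\le\delta_\tau$ when $\sigma\subset\tau$. By (P1), the functions $\delta_\tau$ are uniformly coarsely Lipschitz.

\begin{prop}\label{prop:delta}
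Each of the three quantities
\[
d(x,P_\tau),\qquad \max_{c\in\tau}d(x,P_c),\qquad \delta_\tau(x)
\]
is bounded above in terms of any other, uniformly in $x$ and $\tau$.
\end{prop}

\begin{proof}
The first bounds the second, and the second bounds the third by (P1). Suppose that $\delta_\tau(x)\le r$, and let $x'$ be given by (P3). If $c\in\tau$ cuts $Y$, then
$d_Y(x,x')\le d_Y(x,c)+d_Y(c,x')\le r+A$. For every other $Y$ we have $d_Y(x,x')\le A$. Now (P2) bounds $d(x,x')$.
\end{proof}

Fix a complete hyperbolic metric of finite area on $S$ and represent curves by geodesics. The compact geodesic laminations form a compact metrizable space in the Hausdorff topology. The second part of the next proposition is a standard form of the argument of Kobayashi and Luo (see \cite[Section 4.3]{mm1}).

\begin{prop}\label{prop:lam}
Let $x_n$ be pants decompositions converging in the Hausdorff topology to $L$.
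\begin{enumerate}
\item Suppose that a curve $c$ is a leaf of $L$ and belongs to no $x_n$. If pants decompositions $x_n'$ converge to $L'$ and $i(x_n,x_n')$ is bounded, then no leaf of $L'$ crosses $c$.
\item Let $\nu$ be a minimal lamination which is not a closed curve, and let $Y$ be the subsurface which it fills. If no leaf of $L$ crosses $\nu$, then $d_Y(x_1,x_n)\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
In (1), some component of $x_n$ follows $c$ for a number of turns which tends to infinity. If a leaf of $L'$ crossed $c$, then nearby arcs of $x_n'$ would cross all these turns. Thus $i(x_n,x_n')$ would be unbounded.

For (2), call a Hausdorff convergent sequence of essential simple geodesic arcs or curves in $Y$ {\it good} if its limit does not cross $\nu$. We claim that the limit of a good sequence contains $\nu$. Every term meets a fixed finite union of closed geodesics filling $Y$. So the limit contains a maximal geodesic of $Y$ through an interior point, and this geodesic stays out of the cusps. The complementary regions of $\nu$ in $Y$ are ideal polygons, once-punctured ideal polygons and crowns. Hence the geodesic is a leaf of $\nu$ or is asymptotic to one. The claim follows from the minimality of $\nu$.

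Suppose that $d_Y(x_1,x_n)$ is bounded along a subsequence. After a further extraction, there are convergent sequences $a_n^0,\dots,a_n^m$ with the following properties: $a_n^0$ is an essential component of $x_n\cap Y$; the others are curves in $Y$; consecutive terms meet at most twice; and $a_n^m$ is a fixed curve. The sequence $a_n^0$ is good. An arc which crosses $\nu$ does so infinitely often, so the claim shows that $a_n^{j+1}$ is good whenever $a_n^j$ is. But the fixed curve crosses $\nu$, a contradiction.
\end{proof}

\section{Filling cycles far from a multicurve}

In this section, $S$ is any surface of complexity $k\in\{2,3\}$. Constants depend only on $S$ unless otherwise stated.

For each $X\in\T(S)$, choose a pants decomposition $b(X)$ whose curves have hyperbolic length at most the Bers constant. By the collar lemma, $b(X)$ contains every sufficiently short curve. Also, $d(b(X),b(X'))$ is uniformly bounded when $X$ and $X'$ are at Teichm\"uller distance at most one. The curves of $b(X)$ have uniformly bounded extremal length \cite{maskit}. We put $\delta_\tau(X)=\delta_\tau(b(X))$.

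Rafi proved that Teichm\"uller geodesics do not backtrack in any subsurface \cite[Theorem 6.1]{rafi}. In particular, there is a constant $B_0$ such that
\begin{equation}\label{eq:rafi}
d_Y(b(X),b(X'))\le d_Y(b(X),b(X''))+B_0
\end{equation}
for every $Y$, whenever $X,X',X''$ lie in this order on a Teichm\"uller geodesic.

Let $\tau$ be a nonempty multicurve, regarded as a measured lamination with unit weights. Let $U\subset\ML(S)$ be the open set of those $\lambda$ such that $i(\mu,\tau)+i(\mu,\lambda)>0$ for every nonzero $\mu\in\ML(S)$. Each $X\in\T(S)$ carries a unique integrable holomorphic quadratic differential with vertical foliation $\tau$. Let $\Phi(X)$ be its horizontal foliation. By the theorems of Hubbard--Masur \cite{hm} and Gardiner--Masur \cite{gm}, the map $\Phi:\T(S)\to U$ is a homeomorphism.

For $\lambda\in U$, the points $X(s,\lambda)=\Phi^{-1}(s\lambda)$, $s>0$, trace out a Teichm\"uller geodesic. Both foliations of a quadratic differential have extremal length equal to its area. Hence
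\begin{equation}\label{eq:ext}
\Ext_{X(s,\lambda)}(\tau)=s\,i(\tau,\lambda),\qquad
\Ext_{X(s,\lambda)}(\lambda)=i(\tau,\lambda)/s .
\end{equation}

\begin{lem}\label{lem:flow}
There is a constant $B_1$, independent of $\tau$, such that the following hold.
\begin{enumerate}
\item $\delta_\tau(X(s,\lambda))\ge\delta_\tau(X(1,\lambda))-B_1$ for all $\lambda\in U$ and $s\ge1$.
\item If $\Lambda\subset U$ is compact and contains no weighted multicurve, then $\delta_\tau(X(s,\lambda))\to\infty$ as $s\to\infty$, uniformly for $\lambda\in\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:ext}, the pants decomposition $b(X(s_0,\lambda))$ contains $\tau$ when $s_0$ is small. Applying \eqref{eq:rafi} at the parameters $s_0<1\le s$ gives (1).

Suppose that (2) fails. Then there are $s_n\to\infty$ and $\lambda_n\to\lambda$ in $\Lambda$ such that $\delta_\tau$ is bounded on the sequence $x_n=b(X(s_n,\lambda_n))$. We may assume that $x_n$ has a Hausdorff limit $L$. Minsky's inequality $i(c,\mu)^2\le\Ext(c)\Ext(\mu)$ \cite{minsky} and \eqref{eq:ext} give $i(x_n,\lambda_n)\to0$. So no leaf of $L$ crosses the support of $\lambda$.

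The lamination $\lambda$ has a minimal component $\nu$ which is not a closed curve. Since $i(\nu,\lambda)=0$ and $\lambda\in U$, some $c\in\tau$ crosses $\nu$. Hence $c$ cuts the subsurface $Y$ filled by $\nu$. By Proposition \ref{prop:lam}(2), $d_Y(x_n,c)\to\infty$, a contradiction.
\end{proof}

\begin{prop}\label{prop:teichfill}
There is a constant $B_2$, independent of $\tau$, with the following property. Let $0\le j\le k-2$. Every continuous map from the $j$-sphere to $\T(S)$ on whose image $\delta_\tau\ge r$ extends to a map of the ball on whose image $\delta_\tau\ge r-B_2$.
\end{prop}

\begin{proof}
Compose the map with $\Phi$. Since $U$ is contractible, the result extends to a map $G$ from the $(j+1)$-ball to $U$.

Identify $\ML(S)$ piecewise linearly with $\mathbb R^{2k}$. The weighted multicurves form a countable union $M$ of polyhedra of dimension at most $k$. Approximate $G$ by a piecewise linear map $G_1$. The vectors $v$ for which the image of $G_1+v$ meets $M$ form a countable union of polyhedra of dimension at most $k+j+1<2k$. Hence there are maps $G'$ into $U$, arbitrarily close to $G$, which miss $M$. Choose $G'$ so close that the straight-line homotopy from $G$ to $G'$ stays in $U$ and, when read in $\T(S)$, moves points by Teichm\"uller distance at most one.

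We assemble the extension from three pieces. The first is this homotopy, restricted to the sphere. The second is the homotopy $\Phi^{-1}(sG')$, $1\le s\le s_1$, restricted to the sphere. The third is the map $\Phi^{-1}(s_1G')$ of the ball. On the first piece, $\delta_\tau$ drops by a bounded amount. The same holds on the second, by Lemma \ref{lem:flow}(1). On the third, $\delta_\tau\ge r$ when $s_1$ is large, by Lemma \ref{lem:flow}(2).
\end{proof}

\begin{thm}\label{thm:fill}
There is a constant $N\ge1$ such that for every $r$ there is $R\ge r$ for which the following hold, for every nonempty multicurve $\tau$.
\begin{enumerate}
\item Any two vertices of $P$ with $\delta_\tau\ge R$ are joined by an edge path on which $\delta_\tau\ge r$.
\item If $k=3$, every $1$-cycle of $P$ on whose vertices $\delta_\tau\ge R$ is a sum of closed edge paths of length at most $N$ on which $\delta_\tau\ge r$.
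\end{enumerate}
\end{thm}

\begin{proof}
Let $V(x)\subset\T(S)$ be the set where all curves of $x$ have hyperbolic length at most a constant $l$. It is path connected, by Fenchel--Nielsen coordinates. Since $P$ has finitely many orbits of edges, we can fix $l$ so that $V(x)$ meets $V(x')$ whenever $x$ and $x'$ are adjacent. By the collar lemma, $d(b(X),x)$ is uniformly bounded for $X\in V(x)$.

For (2), it suffices to treat a closed edge path $x_1,\dots,x_m$. Choose a loop in $\T(S)$ made of $m$ consecutive arcs, the $i$-th of which lies in $V(x_i)$. Extend it over a disc by Proposition \ref{prop:teichfill}. Triangulate the disc so that the endpoints of the arcs are vertices, each arc has an interior vertex, and the image of each triangle has Teichm\"uller diameter at most one.

Send each vertex on the $i$-th arc to $x_i$, making either choice at the endpoints. Send each vertex in the interior of the disc to $P$ by $b$. Finally, send edges to geodesics. The boundary is sent to the given path. The boundary of each triangle is sent to a closed path of uniformly bounded length. On all these paths, $\delta_\tau$ is at least $R$ minus a uniform constant. This proves (2).

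For (1), use Proposition \ref{prop:teichfill} with $j=0$ to join a point of $V(x)$ to a point of $V(x')$, and subdivide in the same way.
\end{proof}

\section{Product regions in $P(S)$}

From here to the end of Section 8, each of $S$ and $S'$ is $S_{0,6}$ or $S_{1,3}$. We write $P'=P(S')$.

\begin{defn}
A curve $\gamma$ is {\it bisecting} if it cuts $S$ into two subsurfaces of complexity one, its {\it sides}. Every other curve is {\it ordinary}. A multicurve is {\it ordinary} if all its curves are. The ordinary multicurves form a subcomplex $\Cord(S)$ of $C(S)$. A {\it $2$-curve} is a curve bounding a disc with two punctures.
\end{defn}

Bisecting curves are called domain separating in \cite{bm}. A side is {\it planar} if it is a disc with three punctures. The curves in a planar side are $2$-curves. On $S_{0,6}$ both sides of a bisecting curve are planar. On $S_{1,3}$ one side is planar, and the other is a torus with one hole, whose curves are nonseparating.

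If $c$ is ordinary, then exactly one component of $S\setminus c$ is not a pair of pants. This component has complexity two, and $P_c$ is its pants graph. If $\gamma$ is bisecting, with sides $Y$ and $Z$, then $P_\gamma=F(Y)\times F(Z)$. By (P1), these products are uniformly quasi-isometrically embedded in $P$.

\begin{prop}\label{prop:bisect}
Let $\gamma$ be bisecting and let $c$ be a curve which crosses $\gamma$, for instance any other bisecting curve.
\begin{enumerate}
\item Each side of $\gamma$ contains at most one curve disjoint from $c$.
\item The set of vertices within distance $r$ of both $P_\gamma$ and $P_c$ has diameter bounded in terms of $r$.
\end{enumerate}
\end{prop}

\begin{proof}
The curves in the sides of $\gamma$ are ordinary, so every other bisecting curve crosses $\gamma$. The curve $c$ cuts both sides, and two distinct curves in a side fill that side. This gives (1).

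The only subsurfaces not cut by $\gamma$ are its sides. So every subsurface is cut by $\gamma$ or by $c$. By (P1), any two vertices of the set in (2) have all their projection distances bounded in terms of $r$. Now apply (P2).
\end{proof}

The next theorem combines known results.

\begin{thm}\label{thm:regions}
Let $f:P\to P'$ be a $K$-quasi-isometry.
\begin{enumerate}
\item There is a bijection $\gamma\mapsto\gamma^f$ from the bisecting curves of $S$ to those of $S'$ such that $f(P_\gamma)$ is within Hausdorff distance $C=C(K)$ of $P'_{\gamma^f}$. A quasi-inverse of $f$ induces the inverse bijection.
\item Let $Y,Z$ be the sides of $\gamma$. The sides $Y',Z'$ of $\gamma^f$ can be ordered so that $f|_{P_\gamma}$ is within a finite distance $C_\gamma$ of a product of quasi-isometries $f_Y:F(Y)\to F(Y')$ and $f_Z:F(Z)\to F(Z')$.
\end{enumerate}
\end{thm}

\begin{proof}
By Brock and Masur \cite{bm}, $P'$ is strongly hyperbolic relative to the sets $P'_{\gamma'}$ with $\gamma'$ bisecting. That is, it is asymptotically tree-graded with respect to them; see also \cite{russell}, and \cite{sisto} for the equivalence of the definitions.

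By Dru\c tu and Sapir \cite[Proposition 5.4]{ds}, if no asymptotic cone of a space has a cut point, then every quasi-isometric embedding of that space in $P'$ lies in a neighborhood of one of these sets. The radius depends only on the space and the constants. This applies to a product of two Farey graphs. Using it for $f$ and for a quasi-inverse, together with Proposition \ref{prop:bisect}(2), gives (1).

The Farey graph is quasi-isometric to a regular tree of infinite valence. Its asymptotic cones are therefore geodesically complete real trees which branch everywhere. By Kapovich, Kleiner and Leeb \cite[Theorem B]{kkl}, a quasi-isometry between products of geodesic spaces with this property is at bounded distance from a product map, after reordering the factors. This gives (2).
\end{proof}

\section{The ultrapower of $P(S)$}

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$.

\begin{defn}
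The graph $\hP$ has as vertices the bounded sequences $y=(y_n)$ of vertices of $P$, two sequences being identified if they agree for $\omega$-almost all $n$. Two vertices are adjacent if their terms are adjacent for $\omega$-almost all $n$. The sequences with terms in $P_\tau$ span a subgraph $\hP_\tau$.
\end{defn}

There is no rescaling here: $d(y,y')=\lim_\omega d(y_n,y_n')$. We identify $P$ with the subgraph of constant sequences.

\begin{defn}
For $y\in\hP$, let $L(y)$ be the Hausdorff limit of $y_n$ along $\omega$. We say that {\it $y$ spirals around a curve $c$} if $c$ is a leaf of $L(y)$ and $y\notin\hP_c$.
\end{defn}

\begin{prop}\label{prop:spiral}
Let $y\in\hP$.
\begin{enumerate}
\item The curves around which $y$ spirals, together with the curves $c$ such that $y\in\hP_c$, are pairwise disjoint.
\item The vertex $y$ is constant if and only if it spirals around no curve.
\item If $y$ spirals around $c$ and $y'$ does not, then every edge path from $y$ to $y'$ meets $\hP_c$.
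\item For every $D$ there is $R$, independent of $y$, such that if $d(y,P)\ge R$, then $y$ spirals around a curve $c$ with $d(y,\hP_c)>D$.
\end{enumerate}
\end{prop}

\begin{proof}
Finitely many limits along $\omega$ can be realized along a common subsequence, chosen inside any set belonging to $\omega$. So Proposition \ref{prop:lam} applies to them.

All the curves in (1) are leaves of $L(y)$, which proves (1).

A constant vertex spirals around no curve. Conversely, suppose that $y$ spirals around no curve. Since $y_n$ is bounded, (P1) and Proposition \ref{prop:lam}(2) show that every minimal sublamination of $L(y)$ is a closed curve $c$. By hypothesis, $c\in y_n$ for almost all $n$. The other curves of $y_n$ then avoid a fixed collar of $c$, so no other leaf of $L(y)$ accumulates on $c$. Hence $L(y)$ is a multicurve, and it equals $y_n$ for almost all $n$. This proves (2).

For (3), let $y$ and $y'$ be adjacent vertices outside $\hP_c$, and suppose that $y$ spirals around $c$. Almost every $y_n'$ crosses $c$, so $L(y')$ meets $c$. By Proposition \ref{prop:lam}(1), it does not cross $c$. Thus $c$ is a leaf of $L(y')$, and $y'$ spirals around $c$. Now use induction along the path.

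For (4), suppose that $d(y,\hP_c)\le D$ for every $c$ around which $y$ spirals. We bound $d(y,P)$ in terms of $D$. Suppose that we have a multicurve $\tau$ and a vertex $y'\in\hP_\tau$ with $d(y,y')\le E$. We start with $\tau=\emptyset$ and $y'=y$. If $y'$ is constant, we stop. Otherwise, by (1) and (2), it spirals around a curve $c\notin\tau$ disjoint from $\tau$. If $y$ spirals around $c$, then $d(y,\hP_c)\le D$. If not, then $d(y,\hP_c)\le E$ by (3). In either case, Proposition \ref{prop:delta} bounds $d(y,\hP_{\tau\cup\{c\}})$ in terms of $D$ and $E$. We continue with $\tau\cup\{c\}$. After at most three steps we reach a constant vertex.
\end{proof}

\begin{defn}
For a multicurve $\tau$, let $T_\tau$ be the product of the right Dehn twists about its curves. For $x\in P$, let $t_\tau x=(T_\tau^{\,n}x)_n$.
\end{defn}

This sequence is bounded, because $T_\tau$ fixes $P_\tau$ pointwise. So $t_\tau$ is an isometric embedding of $P$ in $\hP$. It has the following properties.
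\begin{itemize}
\item[(T1)] If $c$ is disjoint from $\tau$, then $d(t_\tau x,\hP_c)=d(x,P_c)$.
\item[(T2)] If $c\in\tau$, then $t_\tau=t_{\tau\setminus\{c\}}$ on $P_c$.
\item[(T3)] If $c\in\tau$ and $c\notin x$, then $t_\tau x$ spirals around $c$.
\item[(T4)] $d(t_\tau x,P)\ge d(x,P_c)$ for each $c\in\tau$.
\end{itemize}
The first two are immediate. For (T3), note that $\frac1nT_\tau^{\,n}x$ converges in $\ML(S)$ to $\sum_{c\in\tau}i(x,c)\,c$. Property (T4) follows from (T1), (T3) and Proposition \ref{prop:spiral}(3).

The next proposition says that twisting about ordinary curves can be undone without approaching a given product region.

\begin{prop}\label{prop:untwist}
For every $r$ there is $R$ with the following property. Let $\tau$ be an ordinary multicurve, $\gamma$ a bisecting curve, and $x\in P$. If $d(t_\tau x,\hP_\gamma)\ge R$, then $t_\tau x$ is joined to a constant vertex by an edge path which stays at distance at least $r$ from $\hP_\gamma$.
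\end{prop}

\begin{proof}
Let $c\in\tau$, and put
\[
Q=\{x'\in P: d(t_\tau x',\hP_\gamma)<r\}.
\]
We show that, if $R$ is large in terms of $r$, then $x$ is joined to $P_c$ by a path in $P$ which avoids $Q$. This suffices. Indeed, by (T2) the image of this path under $t_\tau$ ends in the image of $t_{\tau\setminus\{c\}}$, and the proposition follows by iterating at most three times.

Every curve other than $c$ cuts the complexity two component of $S\setminus c$, and $P_c$ has unbounded projection to the curve graph of that component. Hence $\delta_\sigma$ is unbounded on $P_c$ for every nonempty multicurve $\sigma\ne\{c\}$.

Suppose first that $\tau$ is disjoint from $\gamma$. By (T1), $Q$ is the open $r$-neighborhood of $P_\gamma$, and $d(x,P_\gamma)\ge R$. Proposition \ref{prop:delta} and Theorem \ref{thm:fill}(1), applied to $\{\gamma\}$, give the path.

Suppose now that the set $\tau_1$ of curves of $\tau$ which cross $\gamma$ is nonempty. We claim that the diameter of $Q$ is bounded in terms of $r$. Let $x'\in Q$ and $c_1\in\tau_1$. No vertex of $\hP_\gamma$ spirals around $c_1$, whereas $t_\tau x'$ spirals around $c_1$ or lies in $\hP_{c_1}$. So a shortest path from $t_\tau x'$ to $\hP_\gamma$ meets $\hP_{c_1}$, and $d(x',P_{c_1})<r$ by (T1). By Proposition \ref{prop:delta}, there is $x''\in P_{\tau_1}$ with $d(x',x'')\le r_1$, where $r_1$ depends only on $r$. By (T1) and (T2),
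\[
d(x'',P_\gamma)=d(t_{\tau\setminus\tau_1}x'',\hP_\gamma)=d(t_\tau x'',\hP_\gamma)\le r+r_1 .
\]
Thus $x'$ is within $r+2r_1$ of both $P_\gamma$ and $P_{c_1}$. Proposition \ref{prop:bisect}(2) proves the claim.

If $Q$ is empty, any path will do. Otherwise choose $x_*\in Q$. Then $d(x,x_*)\ge R-r$, and $Q$ lies in a ball about $x_*$ whose radius depends only on $r$. Proposition \ref{prop:delta} and Theorem \ref{thm:fill}(1), applied to the multicurve $x_*$, give the path.
\end{proof}

\section{Transporting cycles of $C(S)$}

Fix a $K$-quasi-isometry $f:P\to P'$. Applied term by term, it gives a $K$-quasi-isometry $\hf:\hP\to\hP'$ which extends $f$. The set $\hf(\hP_\gamma)$ is within Hausdorff distance $C$ of $\hP'_{\gamma^f}$. Let $N$ be the constant of Theorem \ref{thm:fill} for $S$.

\begin{lem}\label{lem:D}
There is $D\ge KN+K$ with the following property. If $\tau$ is an ordinary multicurve, $x\in P$, and $\hf(t_\tau x)$ spirals around a bisecting curve $\gamma^f$, then $d(\hf(t_\tau x),\hP'_{\gamma^f})\le D$.
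\end{lem}

\begin{proof}
Choose $r$ so that $d(y,\hP_\gamma)\ge r$ implies $d(\hf y,\hP'_{\gamma^f})>2K$, for all $y$ and $\gamma$. Let $R$ be given by Proposition \ref{prop:untwist}, and take $D\ge KR+K+C$.

Suppose that $d(\hf(t_\tau x),\hP'_{\gamma^f})>D$. Then $d(t_\tau x,\hP_\gamma)\ge R$. Apply $\hf$ to the vertices of the path given by Proposition \ref{prop:untwist}, and join consecutive images by geodesics. These geodesics have length at most $2K$. We obtain a path from $\hf(t_\tau x)$ to a constant vertex which misses $\hP'_{\gamma^f}$. By Proposition \ref{prop:spiral}(3), $\hf(t_\tau x)$ does not spiral around $\gamma^f$.
\end{proof}

\begin{defn}
A {\it label} of a vertex $y\in\hP$ is an ordinary curve $c$ of $S'$ such that $\hf y$ spirals around $c$ and $d(\hf y,\hP'_c)>D$. Let $\mathcal G$ be the subgraph of $\hP$ spanned by the vertices which have a label. For each such vertex $y$, choose a label $\ell(y)$.
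\end{defn}

\begin{prop}\label{prop:labels}
The labels have the following properties.
\begin{enumerate}
\item The labels of all vertices within distance $N$ of a given vertex are pairwise disjoint. In particular, $\ell:\mathcal G\to\Cord(S')$ is simplicial, and it maps each closed edge path of length at most $N$ into a simplex.
\item There is $R_0$ such that $t_\tau x\in\mathcal G$ whenever $\tau$ is a nonempty ordinary multicurve and $\delta_\tau(x)\ge R_0$.
\end{enumerate}
\end{prop}

\begin{proof}
If $d(y,y_0)\le N$, then $d(\hf y,\hf y_0)\le D$. By Proposition \ref{prop:spiral}(3), $\hf y_0$ spirals around every label of $y$. So (1) follows from Proposition \ref{prop:spiral}(1).

If $\delta_\tau(x)$ is large, then $d(t_\tau x,P)$ is large, by (T4) and Proposition \ref{prop:delta}. Since $f(P)$ is $K$-dense in $P'$, the distance $d(\hf(t_\tau x),P')$ is also large. By Proposition \ref{prop:spiral}(4), $\hf(t_\tau x)$ spirals around a curve $c$ and is at distance more than $D$ from $\hP'_c$. By Lemma \ref{lem:D}, $c$ is ordinary.
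\end{proof}

Let $R_1$ be given by Theorem \ref{thm:fill} for $S$ and $r=R_0$. Let $R_2$ be given by Theorem \ref{thm:fill} for both surfaces of complexity two and $r=R_1$.

For each bisecting curve $\gamma$, we fix a large integer $M_\gamma\ge R_2$, specified below. For each curve $\alpha$ in a side $Y$ of $\gamma$, choose $u(\gamma,\alpha)\in F(Y)$ at distance $M_\gamma$ from $\alpha$. Let $E(\gamma,\alpha)$ be the subgraph of $\hP_\gamma$ spanned by the vertices whose coordinate in $F(Y)$ is the sequence $(T_\alpha^{\,n}u(\gamma,\alpha))_n$.

\begin{prop}\label{prop:phi}
If $M_\gamma$ is large enough, then for each curve $\alpha$ in a side $Y$ of $\gamma$ there is a curve $\varphi_\gamma(\alpha)$ in the corresponding side $Y'$ of $\gamma^f$ which is a label of every vertex of $E(\gamma,\alpha)$. Moreover, $\varphi_\gamma:F(Y)\to F(Y')$ is at finite distance from the quasi-isometry $f_Y$.
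\end{prop}

\begin{proof}
Write $M=M_\gamma$. By fixing a curve in the other side, we regard the ultrapowers of $F(Y)$ and $F(Y')$ as subgraphs of $\hP$ and $\hP'$. We give them their own path metrics. Whether a vertex of $\hP'_{\gamma^f}$ spirals around a curve of $Y'$ depends only on its coordinate in $F(Y')$.

The sequence $a=(T_\alpha^{\,n}u(\gamma,\alpha))_n$ is at distance $M$ from $\alpha$ and spirals around $\alpha$. By Proposition \ref{prop:spiral}(3), it is at distance at least $M$ from every constant. Hence $a'=(f_Ya_n)_n$ is at distance at least $M/K-2K$ from every constant, and at distance at most $KM+K$ from $f_Y\alpha$.

For large $M$, the sequence $a'$ is not constant. By Proposition \ref{prop:spiral}(1) and (2), it spirals around a curve $\alpha'$ of $Y'$. We put $\varphi_\gamma(\alpha)=\alpha'$. A geodesic from $a'$ to $f_Y\alpha$ passes through $\alpha'$, so $d(\alpha',f_Y\alpha)\le KM+K$.

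Let $y\in E(\gamma,\alpha)$. Then $\hf y$ is within $C_\gamma$ of a vertex $y'\in\hP'_{\gamma^f}$ with coordinate $a'$. This vertex spirals around $\alpha'$. By (P1) for $Y'$,
\[
d(y',\hP'_{\alpha'})\ge (M/K-2K-A)/A .
\]
Choose $M$ so that the right side exceeds $D+C_\gamma$. Then $\alpha'$ is a label of $y$, by Proposition \ref{prop:spiral}(3).
\end{proof}

The link of $\gamma$ in $C(S)$ is the complete bipartite graph on the curves of its two sides. Thus $\varphi_\gamma$ is a simplicial map from the link of $\gamma$ to the link of $\gamma^f$.

\begin{defn}
Let $z$ be a $2$-cycle of $C(S)$. For a curve $c$, let $z_c$ be the sum of the edges opposite $c$ in the triangles of $z$ containing $c$. This is a $1$-cycle in the link of $c$. Let $\Gamma(z)$ be the set of bisecting curves $\gamma$ with $z_\gamma\ne0$.
\end{defn}

\begin{thm}\label{thm:transport}
For every $2$-cycle $z$ of $C(S)$ there is a $2$-cycle $z'$ of $C(S')$ such that
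\[
z'_{\gamma^f}=\varphi_\gamma(z_\gamma)
\]
for every bisecting curve $\gamma$ of $S$.
\end{thm}

\begin{proof}
It suffices to prove that
\begin{equation}\label{eq:goal}
\sum_{\gamma}\varphi_\gamma(z_\gamma)\ \text{ is null-homologous in }\Cord(S').
\end{equation}
Indeed, we then obtain $z'$ by adding to a null-homology the cones from $\gamma^f$ over the cycles $\varphi_\gamma(z_\gamma)$.

Let $|z|$ be the finite complex formed by the triangles of $z$ and their faces. Note that each triangle is a pants decomposition with at most one bisecting curve.

\smallskip
{\it Step 1: vertices.} Let $\Delta$ be a triangle of $z$ and let $\alpha\in\Delta$ be ordinary. The complement of $\Delta\setminus\{\alpha\}$ has a component $Y$ of complexity one containing $\alpha$. Let $p(\alpha,\Delta)\in P$ be obtained from $\Delta$ by replacing $\alpha$ with a curve at distance at least $R_2$ from $\alpha$ in $F(Y)$. If $\Delta$ contains a bisecting curve $\gamma$, then $Y$ is a side of $\gamma$, and we use the curve $u(\gamma,\alpha)$.

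\smallskip
{\it Step 2: paths.} Let $\tau$ be a nonempty ordinary simplex and $c\notin\tau$ a vertex, with $\tau\cup\{c\}$ in $|z|$. We choose a $1$-chain $q(\tau,c)$ in $P_c$, on whose vertices $\delta_\tau\ge R_1$, such that
\begin{equation}\label{eq:q}
\partial q(\tau,c)=\sum_{\alpha\in\tau}\ \sum_{\Delta\supset\tau\cup\{c\}}p(\alpha,\Delta).
\end{equation}
The right side has an even number of terms. If $\tau$ is a vertex, this holds because $z$ is a cycle. If $\tau$ is an edge, there are two terms. All the terms lie in $P_c$.

Suppose that $c$ is ordinary. Then $P_c$ is the pants graph of a subsurface of complexity two. Each term has $\delta_\tau\ge R_2$, as computed in that subsurface. Join the terms in pairs by Theorem \ref{thm:fill}(1). On these paths $\delta_\tau\ge R_1$ in the subsurface, and therefore also in $S$.

Suppose that $c=\gamma$ is bisecting, and write $u_\alpha=u(\gamma,\alpha)$. If $\tau=\{\alpha\}$, join the terms in pairs by paths in $P_\gamma$ along which the coordinate $u_\alpha$ is fixed. If $\tau=\{\alpha,\beta\}$, go from $(u_\alpha,\beta)$ to $(u_\alpha,u_\beta)$ with the first coordinate fixed, and then to $(\alpha,u_\beta)$ with the second fixed. In both cases $\delta_\tau\ge R_2$ throughout.

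\smallskip
{\it Step 3: filling and twisting.} Put $q(\emptyset,c)=0$. For a nonempty ordinary simplex $\tau$ of $|z|$, let
\[
w(\tau)=\sum_{c\notin\tau}q(\tau,c)+\sum_{c\in\tau}q(\tau\setminus\{c\},c),
\]
where the first sum is over those $c$ with $\tau\cup\{c\}$ in $|z|$. By \eqref{eq:q}, each term $p(\alpha,\Delta)$ with $\alpha\in\tau\subset\Delta$ occurs in $\partial w(\tau)$ exactly $(3-|\tau|)+(|\tau|-1)=2$ times, and no other term occurs. Thus $w(\tau)$ is a cycle, and $\delta_\tau\ge R_1$ on its vertices.

By Theorem \ref{thm:fill}(2), $w(\tau)$ is a sum of closed paths of length at most $N$ on which $\delta_\tau\ge R_0$. By Proposition \ref{prop:labels}, $t_\tau$ maps these paths into $\mathcal G$, and $\ell$ maps each of their images into a simplex. Hence $\ell(t_\tau w(\tau))$ is null-homologous in $\Cord(S')$.

Now add the cycles $t_\tau w(\tau)$. If $c$ is ordinary, then $q(\tau,c)$ occurs in $w(\tau)$ and in $w(\tau\cup\{c\})$. Its two images cancel by (T2). If $c$ is bisecting, then $q(\tau,c)$ occurs only in $w(\tau)$. Therefore
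\[
\sum_\tau t_\tau w(\tau)=\sum_{\gamma\in\Gamma(z)}\zeta_\gamma,
\qquad\text{where}\quad \zeta_\gamma=\sum_\tau t_\tau q(\tau,\gamma).
\]
So $\sum_\gamma\ell(\zeta_\gamma)$ is null-homologous in $\Cord(S')$.

\smallskip
{\it Step 4: the class of $\ell(\zeta_\gamma)$.} Fix $\gamma\in\Gamma(z)$. For an edge $e=\{\alpha,\beta\}$ of $z_\gamma$, let $m_e=t_e(u_\alpha,u_\beta)$. This vertex lies in both $E(\gamma,\alpha)$ and $E(\gamma,\beta)$. Let $\Delta=e\cup\{\gamma\}$. The path $t_eq(e,\gamma)$ starts at $t_ep(\alpha,\Delta)$, which equals $t_{\{\alpha\}}p(\alpha,\Delta)$ by (T2). It runs in $E(\gamma,\alpha)$ to $m_e$, and then in $E(\gamma,\beta)$ to $t_{\{\beta\}}p(\beta,\Delta)$. The chain $t_{\{\alpha\}}q(\{\alpha\},\gamma)$ also lies in $E(\gamma,\alpha)$. By \eqref{eq:q}, we can therefore write
\[
\zeta_\gamma=\sum_\alpha\zeta_{\gamma,\alpha},\qquad
\partial\zeta_{\gamma,\alpha}=\sum_{e\ni\alpha}m_e ,
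\]
where $\alpha$ runs over the vertices of $z_\gamma$ and $\zeta_{\gamma,\alpha}$ is a $1$-chain in $E(\gamma,\alpha)$.

By Propositions \ref{prop:phi} and \ref{prop:labels}(1), $\ell$ maps $E(\gamma,\alpha)$ into the star of $\varphi_\gamma\alpha$ in $\Cord(S')$. So $\ell(\zeta_{\gamma,\alpha})$ differs by a boundary from $\sum_{e\ni\alpha}[\varphi_\gamma\alpha,\ell(m_e)]$, where a degenerate edge counts as zero. It follows that $\ell(\zeta_\gamma)$ is homologous to
\[
\sum_{e=\{\alpha,\beta\}}\Big([\varphi_\gamma\alpha,\ell(m_e)]+[\ell(m_e),\varphi_\gamma\beta]\Big).
\]
The curves $\varphi_\gamma\alpha$, $\varphi_\gamma\beta$ and $\ell(m_e)$ are all labels of $m_e$, so they span a simplex. Hence $\ell(\zeta_\gamma)$ is homologous to $\sum_e[\varphi_\gamma\alpha,\varphi_\gamma\beta]=\varphi_\gamma(z_\gamma)$. With Step 3, this proves \eqref{eq:goal}.
\end{proof}

\section{Cycles of $C(S)$ with three bisecting vertices}

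Let $\alpha$ be a $2$-curve. Filling in the two punctures which it surrounds gives a surface of complexity one, namely $S_{0,4}$ or $S_{1,1}$. Each ordinary curve $\beta$ in the link of $\alpha$ determines a curve $s_\alpha(\beta)$ on this surface. Disjoint curves have the same image. If $\gamma$ is a bisecting curve disjoint from $\alpha$, then $s_\alpha$ restricts to a bijection from the curves in the side of $\gamma$ not containing $\alpha$ to the curves of the filled surface.

\begin{prop}\label{prop:balance}
Let $z$ be a $2$-cycle containing a triangle $\{\alpha,\gamma,\beta\}$, where $\alpha$ is a $2$-curve and $\gamma$ is bisecting. Then $z$ contains a triangle $\{\alpha,\gamma_*,\beta_*\}$ with $\gamma_*\ne\gamma$ bisecting and $s_\alpha(\beta_*)=s_\alpha(\beta)$.
\end{prop}

\begin{proof}
Let $V$ be the set of ordinary curves in the link of $\alpha$ whose image is $s_\alpha(\beta)$. The $1$-cycle $z_\alpha$ has an even number of edges with exactly one endpoint in $V$. The other endpoint of such an edge is bisecting. Each bisecting vertex of the link has exactly one neighbor in $V$. Since $\{\gamma,\beta\}$ is one such edge, there is another, with a different bisecting vertex.
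\end{proof}

\begin{prop}\label{prop:three}
Let $z$ be a $2$-cycle. Then $\Gamma(z)$ is empty or has at least three elements. If $\Gamma(z)=\{\gamma_1,\gamma_2,\gamma_3\}$, then $z_{\gamma_1}$ has exactly two vertices in each planar side of $\gamma_1$. One of them is disjoint from $\gamma_2$ and crosses $\gamma_3$. The other is disjoint from $\gamma_3$ and crosses $\gamma_2$.
\end{prop}

\begin{proof}
Let $\gamma_1\in\Gamma(z)$ and let $Y$ be a planar side of $\gamma_1$. Since $z_{\gamma_1}$ is a nonzero cycle in a bipartite graph, it has at least two vertices in $Y$. By Proposition \ref{prop:balance}, each of them is disjoint from some other element of $\Gamma(z)$. By Proposition \ref{prop:bisect}(1), each other element of $\Gamma(z)$ is disjoint from at most one of them. All the assertions follow.
\end{proof}

We write an edge of the link of a bisecting curve as $a\otimes b$, and extend this notation bilinearly.

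\begin{prop}\label{prop:threesphere}
Suppose that $S=S_{0,6}$ and $\Gamma(z)=\{\gamma_1,\gamma_2,\gamma_3\}$. Then exactly two curves $a,b$ are disjoint from both $\gamma_1$ and $\gamma_2$, and
\[
z_{\gamma_1}=(a+a_1)\otimes(b+b_1),\qquad z_{\gamma_2}=(a+a_2)\otimes(b+b_2),
\]
where $s_a(b_1)=s_a(b_2)$. The curve $\gamma_3$ is determined by $\gamma_1$, $\gamma_2$ and $z_{\gamma_1}$.
\end{prop}

\begin{proof}
The existence of $a,b$ and the two formulas follow from Propositions \ref{prop:three} and \ref{prop:bisect}(1). Apply Proposition \ref{prop:balance} to the triangle $\{a,\gamma_1,b_1\}$. Since $a$ crosses $\gamma_3$, the second triangle is $\{a,\gamma_2,b\}$ or $\{a,\gamma_2,b_2\}$. The curves $b$ and $b_1$ are distinct and lie in the same side of $\gamma_1$, so $s_a(b)\ne s_a(b_1)$. Hence $s_a(b_2)=s_a(b_1)$.

This equation determines $b_2$ from $\gamma_2$, $a$ and $b_1$. The curves $a_1,b_1,b_2$ are distinct, since $a_1$ and $b_1$ cross $\gamma_2$ while $b_2$ does not. All three are disjoint from $\gamma_3$, so two of them lie in the same side of $\gamma_3$. By Proposition \ref{prop:bisect}(1), no other bisecting curve is disjoint from all three.
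\end{proof}

We now construct such cycles. For the sphere, they are the associahedral spheres of Birman, Broaddus and Menasco \cite{bbm}. For the torus, they are built from the hexagons studied by Kida \cite{kida}.

\begin{defn}
Regard the $n$ punctures of $S$ as marked points on a closed surface. A {\it necklace} is an embedded circle through all the marked points, required to be nonseparating when $S=S_{1,3}$. We number its arcs $e_1,\dots,e_n$ cyclically, with indices modulo $n$. Let $\alpha_i$ and $\gamma_i$ be the boundaries of regular neighborhoods of $e_i$ and $e_i\cup e_{i+1}$ respectively. Let $H_i$ be the half twist about $e_i$.
\end{defn}

The $\alpha_i$ are $2$-curves and the $\gamma_i$ are bisecting. On either surface there are exactly three curves $\gamma_i$, since $\gamma_{i+3}=\gamma_i$. Adjacent curves in the Farey graph of a disc with three punctures surround arcs which form a path through those punctures. This gives the following two facts.
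\begin{itemize}
\item[(N1)] The curves $\alpha_i,\alpha_{i+1}$ are adjacent in the Farey graph of a planar side of $\gamma_i$. Conversely, given a bisecting curve $\gamma$ and an oriented Farey edge in each planar side, there is a necklace with $\gamma_1=\gamma$ for which these edges are $(\alpha_1,\alpha_2)$ and, on the sphere, $(\alpha_4,\alpha_5)$.
\item[(N2)] The half twist $H_2$ fixes $\gamma_1,\gamma_2,\alpha_2$ and, on the sphere, $\alpha_4,\alpha_5,\alpha_6$. For $i=1,3$, the two Farey triangles containing the edge $\{\alpha_i,\alpha_2\}$ have third vertices $H_2^{\pm1}\alpha_i$.
\end{itemize}

On the torus, let $h$ be the curve parallel to the necklace. Let $v_1,v_2,v_3$ be disjoint curves such that $v_i$ meets $h$ once and meets the necklace once, in $e_i$. The twists about $h,v_1,v_2,v_3$ generate the pure mapping class group of $S_{1,3}$. Those about $h,v_1,v_3$ generate the pure mapping class group of the copy of $S_{1,2}$ outside $\alpha_2$ \cite{gervais}.

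A {\it slope} is a curve on the closed torus. Each nonseparating curve on a punctured torus has a slope, obtained by filling in the punctures. Let $\beta_i(s)$ be the curve of slope $s$ in the nonplanar side of $\gamma_i$. Then $\beta_i$ is an isomorphism of Farey graphs.

\begin{prop}\label{prop:necklace}
Fix a necklace.
\begin{enumerate}
\item If $S=S_{0,6}$, there is a $2$-cycle $z$ with $\Gamma(z)=\{\gamma_1,\gamma_2,\gamma_3\}$ and
\[
z_{\gamma_i}=(\alpha_i+\alpha_{i+1})\otimes(\alpha_{i+3}+\alpha_{i+4}).
\]
\item If $S=S_{1,3}$ and $s_1,\dots,s_4$ are distinct slopes, there is a $2$-cycle $z$ with $\Gamma(z)=\{\gamma_1,\gamma_2,\gamma_3\}$ and
\[
z_{\gamma_i}=(\alpha_i+\alpha_{i+1})\otimes\big(\beta_i(s_1)+\dots+\beta_i(s_4)\big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
For (1), take the twelve triangles prescribed by the formula, together with $\{\alpha_1,\alpha_3,\alpha_5\}$ and $\{\alpha_2,\alpha_4,\alpha_6\}$. Each edge lies in exactly two of these triangles.

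For (2), let $W_m(s)$ be the subcomplex of $C(S_{1,m})$ spanned by the nonseparating curves of slope $s$. Then $W_1(s)$ is a point. By Kent, Leininger and Schleimer \cite[Theorem 7.1]{kls}, the preimage of every point under the simplicial map $W_{m+1}(s)\to W_m(s)$ which forgets a puncture is a tree. Such a map is a homotopy equivalence. Hence $W_2(s)$ and $W_3(s)$ are contractible.

The curves of slope $s$ disjoint from $\alpha_{i+1}$ span a copy of $W_2(s)$. Choose a path $\pi_i$ in it from $\beta_i(s)$ to $\beta_{i+1}(s)$. Let $\theta(s)$ be the sum of the following chains: the six triangles $\{\gamma_i,\alpha_i,\beta_i(s)\}$ and $\{\gamma_i,\alpha_{i+1},\beta_i(s)\}$; the three cones from $\alpha_{i+1}$ over $\pi_i$; and a $2$-chain in $W_3(s)$ with boundary $\pi_1+\pi_2+\pi_3$. Then
\[
\partial\theta(s)=\sum_{i=1}^3\big([\alpha_i,\gamma_i]+[\gamma_i,\alpha_{i+1}]\big),
\]
which does not depend on $s$. So $z=\theta(s_1)+\dots+\theta(s_4)$ is the required cycle.
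\end{proof}

\section{Recognizing $2$-curves}

Let $f:P\to P'$ be a quasi-isometry and let $\varphi_\gamma$ be the maps of Proposition \ref{prop:phi}. Given a necklace, we write $\varphi_i=\varphi_{\gamma_i}$. We say that $\varphi_\gamma$ {\it collapses} a Farey edge if it identifies its endpoints. On each side, $\varphi_\gamma$ is a quasi-isometry, so some edge in that side is not collapsed.

In the proofs of Propositions \ref{prop:torus} and \ref{prop:consistent}, we show that something is constant on an orbit by checking it on generators. This method is due to Putman \cite{putman}.

\begin{prop}\label{prop:torus}
Suppose that $S=S_{1,3}$. Then $S'=S_{1,3}$. Each $\varphi_\gamma$ maps the planar side of $\gamma$ to the planar side of $\gamma^f$ and collapses no edge of it.
\end{prop}

\begin{proof}
Fix a necklace. Choose four slopes so far apart that, for each $i$, the four curves $\varphi_i\beta_i(s_j)$ are distinct. Proposition \ref{prop:necklace}(2) and Theorem \ref{thm:transport} give a $2$-cycle $z'$ with $\Gamma(z')\subset\{\gamma_1^f,\gamma_2^f,\gamma_3^f\}$ and
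\begin{equation}\label{eq:torus}
z'_{\gamma_i^f}=(\varphi_i\alpha_i+\varphi_i\alpha_{i+1})\otimes\sum_{j=1}^4\varphi_i\beta_i(s_j).
\end{equation}
This link vanishes exactly when $\varphi_i\alpha_i=\varphi_i\alpha_{i+1}$. By Proposition \ref{prop:three}, this happens for every $i$ or for none. In the first case, say that the necklace collapses.

Each twist $T$ about one of $h,v_1,v_2,v_3$ fixes $\gamma_i$, $\alpha_i$ and $\alpha_{i+1}$ for some $i$. So, for any mapping class $g$, the image of the necklace under $gT$ collapses if and only if its image under $g$ does. These twists generate the pure mapping class group, which acts transitively on isotopy classes of unnumbered necklaces. Thus all necklaces collapse or none does. Some edge in a planar side is not collapsed, so (N1) shows that no necklace collapses. By (N1) again, no edge in a planar side is collapsed.

Now $\Gamma(z')$ has three elements. By \eqref{eq:torus}, $z'_{\gamma_1^f}$ has four vertices in the side which corresponds to the nonplanar side of $\gamma_1$. By Proposition \ref{prop:three}, that side is not planar. The remaining assertions follow.
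\end{proof}

Applying this to $f$ and to a quasi-inverse, we obtain the following.

\begin{cor}\label{cor:distinct}
The graphs $P(S_{1,3})$ and $P(S_{0,6})$ are not quasi-isometric.
\end{cor}

From now on we may assume that $S'=S$.

\begin{prop}\label{prop:sphere}
If $S=S_{0,6}$, then no $\varphi_\gamma$ collapses an edge.
\end{prop}

\begin{proof}
Suppose that some edge in a side $Y$ of $\gamma$ is collapsed. Some other edge in $Y$ is not. Any two Farey triangles are joined by a chain of triangles in which consecutive ones share an edge. Hence some triangle has edges of both kinds. Name its vertices $a,b,b'$ so that
\[
\varphi_\gamma b=\varphi_\gamma b'\ne\varphi_\gamma a .
\]
By (N1), there is a necklace with $\gamma_1=\gamma$, $\alpha_1=b$ and $\alpha_2=a$, such that $\{\alpha_4,\alpha_5\}$ is not collapsed by $\varphi_\gamma$. By (N2), $b'=Hb$, where $H$ is $H_2$ or $H_2^{-1}$.

Let $z$ be the cycle of Proposition \ref{prop:necklace}(1). Apply Theorem \ref{thm:transport} to $z$ and to $Hz$, obtaining cycles $z'$ and $z''$. They have the same nonzero link at $\gamma_1^f$. By Proposition \ref{prop:three},
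\[
\Gamma(z')=\{\gamma_1^f,\gamma_2^f,\gamma_3^f\},\qquad
\Gamma(z'')=\{\gamma_1^f,\gamma_2^f,(H\gamma_3)^f\}.
\]
Proposition \ref{prop:threesphere} gives $\gamma_3^f=(H\gamma_3)^f$, so $\gamma_3=H\gamma_3$. But then $\gamma_3$ is disjoint from both $b$ and $b'$, contrary to Proposition \ref{prop:bisect}(1).
\end{proof}

\begin{prop}\label{prop:consistent}
Let $\alpha$ be a $2$-curve. Then $\varphi_\gamma(\alpha)$ is a $2$-curve, and it is the same for all bisecting curves $\gamma$ disjoint from $\alpha$.
\end{prop}

\begin{proof}
The first assertion holds because planar sides are mapped to planar sides. We next prove that, for every necklace,
\begin{equation}\label{eq:consistent}
\varphi_1\alpha_2=\varphi_2\alpha_2 .
\end{equation}
Let $z'$ be obtained by applying Theorem \ref{thm:transport} to the cycle of Proposition \ref{prop:necklace}. On the torus, we choose the slopes as for \eqref{eq:torus}. By Propositions \ref{prop:torus} and \ref{prop:sphere}, $\Gamma(z')=\{\gamma_1^f,\gamma_2^f,\gamma_3^f\}$.

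Consider the side of $\gamma_1^f$ containing $\varphi_1\alpha_2$. By Propositions \ref{prop:three} and \ref{prop:bisect}(1), it contains exactly one curve disjoint from $\gamma_2^f$, and this curve is $\varphi_1\alpha_1$ or $\varphi_1\alpha_2$. The same argument for the image of the necklace under $H_2$ shows that this curve is $\varphi_1H_2\alpha_1$ or $\varphi_1\alpha_2$. The Farey edge $\{\alpha_1,H_2\alpha_1\}$ is not collapsed. So the curve is $\varphi_1\alpha_2$. Reversing the numbering of the necklace shows likewise that $\varphi_2\alpha_2$ is disjoint from $\gamma_1^f$. Thus both curves in \eqref{eq:consistent} are disjoint from $\gamma_1^f$ and $\gamma_2^f$.

On the torus, they are $2$-curves, so both lie in the planar side of $\gamma_1^f$. Proposition \ref{prop:bisect}(1) then gives \eqref{eq:consistent}.

On the sphere, the same reasoning applies to $\alpha_5$. Hence the two curves disjoint from $\gamma_1^f$ and $\gamma_2^f$ are
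\[
\{\varphi_1\alpha_2,\varphi_1\alpha_5\}=\{\varphi_2\alpha_2,\varphi_2\alpha_5\}.
\]
Suppose that \eqref{eq:consistent} fails, and put $a=\varphi_1\alpha_2=\varphi_2\alpha_5$ and $b=\varphi_1\alpha_5=\varphi_2\alpha_2$. Then
\[
z'_{\gamma_1^f}=(a+\varphi_1\alpha_1)\otimes(b+\varphi_1\alpha_4),\qquad
z'_{\gamma_2^f}=(a+\varphi_2\alpha_6)\otimes(b+\varphi_2\alpha_3).
\]
Proposition \ref{prop:threesphere} gives $s_a(\varphi_2\alpha_3)=s_a(\varphi_1\alpha_4)$. For the image of the necklace under $H_2$, it gives $s_a(\varphi_2H_2\alpha_3)=s_a(\varphi_1\alpha_4)$, by (N2). The map $s_a$ is injective on the side of $\gamma_2^f$ containing $b$. So $\varphi_2\alpha_3=\varphi_2H_2\alpha_3$, contrary to Proposition \ref{prop:sphere}. This proves \eqref{eq:consistent}.

Now choose a necklace with $\alpha_2=\alpha$. On the sphere, let $G$ be generated by $H_4,H_5,H_6$. On the torus, let $G$ be generated by the twists about $h,v_1,v_3$. In either case, $G$ fixes $\alpha$ and acts transitively on the bisecting curves disjoint from $\alpha$. By \eqref{eq:consistent},
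\[
\varphi_{g\gamma_1}(\alpha)=\varphi_{g\gamma_2}(\alpha)\qquad\text{for all } g\in G.
\]
Each generator of $G$ fixes $\gamma_1$ or $\gamma_2$. So this common value does not change when $g$ is multiplied on the right by a generator or its inverse. It is therefore independent of $g$.
\end{proof}

\section{Quasi-isometries of $P(S)$ are geometric}

\begin{prop}\label{prop:geometric}
Let $S$ be $S_{0,6}$ or $S_{1,3}$, and let $f:P\to P$ be a quasi-isometry. Then there is a unique $g\in\Mod^\pm(S)$ such that $g\gamma=\gamma^f$ for every bisecting curve $\gamma$.
\end{prop}

\begin{proof}
Every separating curve on $S$ is bisecting or is a $2$-curve. Put $\varphi(\gamma)=\gamma^f$ for a bisecting curve $\gamma$. For a $2$-curve $\alpha$, let $\varphi(\alpha)$ be the curve given by Proposition \ref{prop:consistent}.

If $\alpha$ is disjoint from $\gamma$, then $\varphi(\alpha)=\varphi_\gamma(\alpha)$ is disjoint from $\gamma^f$. Two distinct disjoint $2$-curves occur only on the sphere. They lie in opposite sides of some bisecting curve $\gamma$, so their images lie in opposite sides of $\gamma^f$. Thus $\varphi$ is a simplicial map of $\Csep(S)$.

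The bisecting curves disjoint from a $2$-curve $\alpha$ fill the complement of the disc bounded by $\alpha$. Hence $\alpha$ is the only curve disjoint from all of them. It follows that a simplicial map of $\Csep(S)$ which fixes every bisecting curve is the identity.

Let $\psi$ be the map obtained in the same way from a quasi-inverse of $f$. Then $\psi\varphi$ and $\varphi\psi$ fix every bisecting curve, so both are the identity. Thus $\varphi$ is an automorphism, and it is the only one extending $\gamma\mapsto\gamma^f$. Theorem \ref{thm:aut} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $S$ is $S_{0,6}$ or $S_{1,3}$. Let $f$ be a $K$-quasi-isometry of $P$, and let $g$ be given by Proposition \ref{prop:geometric}. Since $P$ has finitely many orbits of vertices, there is a constant $A_0$ such that each vertex $x$ is within $A_0$ of $P_\gamma$ and $P_{\gamma_*}$ for two distinct bisecting curves $\gamma,\gamma_*$. By Theorem \ref{thm:regions}(1), both $fx$ and $gx$ are within $KA_0+K+C$ of each of $P_{g\gamma}$ and $P_{g\gamma_*}$. Proposition \ref{prop:bisect}(2) now bounds $d(fx,gx)$ in terms of $K$.

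For $S_{2,0}$, the quotient by the hyperelliptic involution induces an isomorphism $C(S_{2,0})\to C(S_{0,6})$. It is equivariant with respect to a surjection $\Mod^\pm(S_{2,0})\to\Mod^\pm(S_{0,6})$ whose kernel is generated by that involution (\cite{bh}, \cite{luo}). This identifies the vertex sets of the two pants graphs equivariantly. Both graphs are connected and have finitely many orbits of edges, so the identification is a quasi-isometry. Hence (1) for $S_{2,0}$ follows from (1) for $S_{0,6}$, and (2) follows from Corollary \ref{cor:distinct}.

Finally, Brock's equivariant quasi-isometry \cite{brock} carries both statements over to the Weil--Petersson metric.
\end{proof}

By Proposition \ref{prop:bisect}(2), a mapping class of $S_{0,6}$ or $S_{1,3}$ which moves the vertices of $P$ a bounded distance fixes every bisecting curve. By the uniqueness in Proposition \ref{prop:geometric}, it is trivial. This determines the groups of quasi-isometries modulo bounded distance.

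\begin{cor}
For $S=S_{0,6}$ and $S=S_{1,3}$, the quasi-isometry group of $P(S)$, and of $\T(S)$ with the Weil--Petersson metric, is $\Mod^\pm(S)$. For $S=S_{2,0}$, it is the quotient of $\Mod^\pm(S)$ by the hyperelliptic involution.
\end{cor}

\end{document}
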